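\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Cr}{\mathcal C}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{Nonlinearizable and maximal tori of the Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cremona group $\Cr_n$ over an algebraically closed field of
characteristic zero other than $\overline{\QQ}$. First, we construct explicit
varieties $X$ of every dimension $\geqslant 3$ such that $X\times\A^2$ is
rational, while $X\times\A^1$ is not birationally isomorphic to any product
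$Y\times\A^2$. We deduce that, for $n\geqslant5$, a connected affine algebraic
group of dimension $d$ has a locally free rational action on $\A^n$ with a
nonrational field of invariants if and only if $1\leqslant d\leqslant n-3$.
Popov proved the existence for $d=n-3$. Then we show that, for $d\geqslant2$,
the group $\Cr_n$ has a $d$-dimensional maximal torus if and only if $d=n$ or
$d\leqslant n-3$; in the latter case such tori form infinitely many conjugacy
classes. The existence of one-dimensional maximal tori is left open. Finally,
we prove that $\Cr_n$, $n\geqslant2$, contains a nonlinearizable, but stably
linearizable element of infinite order if and only if $n\geqslant4$.
\end{abstract}

\maketitle

\section{Introduction}

The maximal tori of an affine algebraic group are conjugate. This fails for the
Cremona group $\Cr_n$ of birational automorphisms of $\A^n$. Popov
\cite[Theorem 5]{Pop13} proved that, for $n\geqslant5$, every connected affine
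algebraic group of dimension $n-3$ acts rationally and locally freely on $\A^n$
with a nonrational field of invariants. He deduced that $\Cr_n$ then contains an
$(n-3)$-dimensional maximal torus, which answered a question of Hirschowitz
\cite{Hir72}, and also a nonlinearizable, but stably linearizable element of
infinite order \cite[Corollaries 5 and 6]{Pop13}. The dimensions $n-2$ and $n-1$
do not occur for maximal tori. The subject of this paper is the range of
dimensions in which these three statements hold.

The codimension $3$ comes from the stably rational nonrational threefolds of
Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS85}, which
become rational after multiplication by $\A^2$ by a theorem of Shepherd-Barron
\cite{SB04}. A nonlinearizable one-dimensional torus requires more, namely, a
nonrational variety that becomes rational after multiplication by $\A^1$. Such a
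variety has been found only recently. Tschinkel and Zhang \cite{TZ26}
constructed smooth cubic threefolds $Y$ with $Y\times\A^{11}$ rational, and Gong
and Xu \cite{GX26} proved that $Y\times\A^1$ is nonrational. This gives a
nonlinearizable one-dimensional torus in $\Cr_n$ for some $n$ between $5$ and
$14$.

In Section \ref{conic} we consider threefolds of the kind used in \cite{BCSS85}
and show that some of them need exactly two extra variables. As in \cite{GX26},
the obstruction comes from the theory of Hodge atoms \cite{KKPY25}; the required
quantum computation is that of Cavenaghi, Katzarkov, Pomerleano and Zhang
\cite{CKPZ26}. In Section \ref{special} we pass to all dimensions by means of the
specialization of birational types of Kontsevich and Tschinkel \cite{KT19}.

Section \ref{tori} contains the main results. We extend Popov's theorem from
$d=n-3$ to the whole range $1\leqslant d\leqslant n-3$ for every $n\geqslant5$
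(Theorem \ref{main}), and we find maximal tori of all dimensions
$2\leqslant d\leqslant n-3$ (Theorem \ref{max}). In each case we obtain
infinitely many conjugacy classes. We do not know whether one-dimensional maximal
tori exist for $n\geqslant4$. What we prove instead is that every $\Cr_n$,
$n\geqslant5$, has a one-dimensional torus lying in no three-dimensional one.
In Section \ref{elements} we replace the bound $n\geqslant5$ for elements of
infinite order by the optimal bound $n\geqslant4$ (Theorem \ref{order}).

\medskip
\noindent{\it Conventions and notation}
\smallskip

\noindent
The ground field $k$ is algebraically closed of characteristic zero. We assume
that it contains an element $t$ transcendental over $\QQ$; this is not used in
Section \ref{conic}. We follow the terminology of \cite{Pop13}.

\begin{itemize}
\item[---] $X\approx Y$ means that the irreducible varieties $X$ and $Y$ are
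birationally isomorphic.
\item[---] $X$ is \emph{$r$-ruled} if $X\approx Y\times\A^r$ for some $Y$.
\item[---] A field is \emph{pure} over $k$ if it is the function field of a
rational variety.
\item[---] A rational action is \emph{locally free} if, on a model where it is
regular, the points of a dense open subset have trivial stabilizers.
\item[---] An element or a subgroup of $\Cr_n$ is \emph{linearizable} if it is
conjugate in $\Cr_n$ to an element or a subgroup of ${\rm GL}_n$. It is
\emph{stably linearizable} if this holds in some $\Cr_N\supseteq\Cr_n$, the
action on the new coordinates being trivial.
\end{itemize}

The relation $X\approx Y$ and the property of being $r$-ruled are not affected by
an extension of algebraically closed fields. We use this, and the resulting
Lefschetz principle, without further comment.

\section{Ch\^atelet surfaces and conic bundles}\label{conic}

The first lemma is due to Shepherd-Barron \cite{SB04}. We need it over a
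nonclosed field, so we include a short proof. As in \cite{BCSS85}, it passes
through an auxiliary intersection of two quadrics.

\begin{lemma}\label{two}
Let $K$ be a field of characteristic zero and let $P\in K[x]$ be a monic
irreducible cubic whose discriminant $a$ is not a square. Let $S$ be the surface
$y^2-az^2=P(x)$. Then $S\times\A^2$ is rational over $K$.
\end{lemma}

\begin{proof}
Let $L=K(\theta)$, where $\theta$ is a root of $P$. Regard $L$ as an affine space
over $K$ and put
\[
W:=\{(\alpha,\beta,x)\in L\times L\times\A^1\mid \alpha^2-a\beta^2=x-\theta\}.
\]
Over $\overline K$ this is the fiber product of three flat families of conics
over $\A^1$. Hence, $W$ is an irreducible fourfold.

Let $C$ be the smooth projective conic over $F:=K(x)$ with function field $K(S)$.
The two other roots of $P$ generate $L(\sqrt a)$ and are conjugate over $L$.
Therefore, $P(x)/(x-\theta)$ is a norm from $L(\sqrt a)(x)$ to $L(x)$, and over
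$L(x)$ the conic $C$ is birationally isomorphic to
$\alpha^2-a\beta^2=x-\theta$. So the generic fiber of $W\to\A^1$ is birationally
isomorphic to the Weil restriction $R$ of $C_{L(x)}$ from $L(x)$ to $F$.

Let $I$ be the $F$-variety of isomorphisms $\PP^1\to C$. Evaluation at
$\theta\in\PP^1(L)$ is an open embedding $I\to R$, because ${\rm PGL}_2$ acts
simply transitively on ordered triples of distinct points. Evaluation at $\infty$
is a morphism $I\to C$. As $C$ is isomorphic to $\PP^1$ over $F(C)$, its generic
fiber is isomorphic to the group of affine transformations of a line, which is a
rational surface. Thus, $W\approx S\times\A^2$ over $K$.

Now write $L=K\oplus L_0$ and $\alpha=s_1+\alpha_0$, $\beta=s_2+\beta_0$
accordingly. In the two-dimensional space $L/K$ the equation of $W$ reads
\[
2s_1\alpha_0-2as_2\beta_0=-\theta-\alpha_0^2+a\beta_0^2 .
\]
If $\alpha_0,\beta_0$ is a basis of $L_0$, it has a unique solution $(s_1,s_2)$,
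and then $x$ is determined as well. Hence, $W\approx L_0\times L_0=\A^4$.
\end{proof}

We apply this to $K=k(u)$.

\begin{definition}
Let $e\geqslant1$. An irreducible polynomial $P=x^3+p(u)x+q(u)\in k[u,x]$ is
\emph{admissible of type $(e,\nu)$} if $\deg p\leqslant2e$, $\deg q\leqslant3e$,
and its discriminant $a=-4p^3-27q^2$ has degree $6e$, has exactly $\nu>0$ simple
roots, and has no roots of multiplicity $>2$. We then denote by $X_P$ the
threefold
\[
y^2-a(u)z^2=P(u,x).
\]
\end{definition}

\begin{example}\label{ex1}
The polynomial $x^3-3x-2u^{3e}$ has $a=108(1-u^{6e})$. It is admissible of type
$(e,6e)$.
\end{example}

\begin{example}\label{ex2}
Put $b=1+u^2-u^4$. The polynomial $x^3-3bx-2b$ has $a=108\,b^2u^2(1-u^2)$. It is
admissible of type $(2,2)$.
\end{example}

In both examples irreducibility follows from Eisenstein's criterion.

Recall that a \emph{standard conic bundle} is a flat morphism of a smooth
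projective threefold onto a smooth projective surface whose fibers are plane
conics and whose relative Picard number is one.

\begin{lemma}\label{model}
Let $P$ be admissible of type $(e,\nu)$ with $e+\nu\geqslant4$. Then $X_P$ is
birationally isomorphic to a standard conic bundle over a rational surface $Z$ of
Picard number $\rho(Z)\geqslant2\nu+2$, with a discriminant curve $\Delta$ such
that $2K_Z+\Delta$ is nef.
\end{lemma}

\begin{proof}
Consider the Hirzebruch surface $\mathbf F_e$ with the charts $(u,x)$ and
$(1/u,x/u^e)$. Let $\Phi$ be the class of a fiber, $\Sigma$ the section
$x=\infty$, $\Gamma$ the curve $P=0$, and $\Phi_1,\dots,\Phi_\nu$ the fibers over
the simple roots of $a$. Then $\Gamma\cap\Sigma=\varnothing$,
$\Gamma\sim3\Sigma+3e\Phi$ and $K_{\mathbf F_e}\sim-2\Sigma-(e+2)\Phi$. So, for
$\Delta_0:=\Gamma+\Sigma+\sum_j\Phi_j$, we have
\begin{equation}\label{adj}
2K_{\mathbf F_e}+\Delta_0\sim(e+\nu-4)\Phi .
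\end{equation}
The fiber $\Phi_j$ meets $\Gamma$ at two smooth points of $\Gamma$. At one of them
it is simply tangent to $\Gamma$. At the other, say $x=r_j$, it is transversal.
Over a double root of $a$, either $P$ has a double root, and $\Gamma$ has a node;
or $P$ has a triple root, $q$ has a simple zero, and $\Gamma$ is smooth. Over the
remaining points, including $u=\infty$, the curve $\Gamma$ is \'etale.

Let $Z$ be obtained by blowing up every node of $\Gamma$ once and every point of
tangency twice, so as to separate the branches. Let $\Delta$ be the strict
transform of $\Delta_0$. Then $\rho(Z)\geqslant2\nu+2$ and $\Delta$ has simple
normal crossings. Each center is a double point of the current strict transform
of $\Delta_0$. Hence, $2K_Z+\Delta$ is the pullback of \eqref{adj}, and it is nef.

We compute the residues of the quaternion class $(a,P)$ along the curves of $Z$.
Along $\Gamma$ and $\Sigma$ the residue is the square class of $a$, and along
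$\Phi_j$ it is that of $x-r_j$. These classes define connected double covers of
the components of $\Delta$, branched exactly at the singular points of $\Delta$.
Along the fibers over double roots of $a$, the exceptional curves over nodes and
the second exceptional curves over points of tangency, the orders of $a$ and $P$
are both even. Along the first exceptional curve over a point of tangency both
orders are $1$ and $a/P$ restricts to a constant. Along the fiber $u=\infty$ the
function $a/u^{6e}$ restricts to a nonzero constant. So all the residues outside
$\Delta$ are trivial.

For such data on a rational surface there is a standard conic bundle over $Z$
with discriminant curve $\Delta$ and the given double covers; see \cite{AM72},
\cite[Sect.~5]{Sar82}, \cite[Sect.~3]{Pro18}. Since ${\rm Br}\,Z=0$, its generic
fiber has class $(a,P)$; whence the claim.
\end{proof}

We shall use the following facts from \cite[Sect.~5]{KKPY25}, which rest on
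Iritani's blowup formula \cite{Iri23}. To every smooth complex projective variety
$V$ there corresponds a finite multiset $\CF(V)$ of \emph{Hodge atoms}. Its members
are indexed by the eigenvalues of quantum multiplication by the Euler vector field
on $H^*(V)$, taken at a general point of the locus of Hodge classes. Let
$\rho_\alpha$ be the dimension of the space of Hodge classes in the generalized
eigenspace of an atom $\alpha$, and let $h_\alpha$ be the dimension of the part of
this eigenspace of Hodge types $(i+2,i)$. These numbers depend only on $\alpha$.
Moreover:
\begin{itemize}
\item[(A1)] if $V'$ is the blowup of $V$ along a smooth subvariety $Y$ of
codimension $r$, then $\CF(V')=\CF(V)+(r-1)\CF(Y)$;
\item[(A2)] if $V'$ is the projectivization of a vector bundle of rank $r$ on $V$,
then $\CF(V')=r\CF(V)$;
\item[(A3)] if $K_V$ is nef, then $V$ has a single atom.
\end{itemize}
We also use \cite[Theorem B]{CKPZ26}:
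\begin{itemize}
\item[(B)] if $V\to Z$ is a standard conic bundle over a rational surface and
$2K_Z+\Delta$ is nef, then $V$ is nonrational, and multiplication by the Euler
vector field on the even big quantum cohomology of $V$, at the generic value of
the parameters, has an eigenvalue of algebraic multiplicity $\rho(Z)+2$.
\end{itemize}

\begin{lemma}\label{one}
Let $P$ be admissible of type $(e,\nu)$.
\begin{itemize}
\item[(a)] If $e+\nu\geqslant4$, then $X_P$ is nonrational.
\item[(b)] If $\nu\geqslant6$, then $X_P\times\A^1$ is not $2$-ruled, and $\nu$ is
bounded above in terms of the birational class of $X_P\times\A^1$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $k=\mathbf C$. Part (a) follows from Lemma \ref{model} and (B).

Call an atom $\alpha$ \emph{large} if $h_\alpha=0$ and $\rho_\alpha>12$. We claim
that varieties of dimension $\leqslant2$ have no large atoms. This is clear for
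points and curves. By (A1) and (A2) it remains to consider a surface $Y$ with
$K_Y$ nef. By (A3) its only atom has $h_\alpha=p_g(Y)$. If $p_g(Y)=0$, then
Noether's formula gives
\[
\rho_\alpha=2+b_2(Y)=12-8q(Y)-K_Y^2\leqslant12 .
\]
This proves the claim. By (A1) and weak factorization \cite{AKMW02}, the finite
multiset of large atoms is therefore a birational invariant of smooth projective
fourfolds. By (A2) it is empty for $\PP^4$.

Let $V\to Z$ be the conic bundle from Lemma \ref{model}. As $h^{2,0}(V)=0$, the
even cohomology of $V$ is spanned by Hodge classes. So the locus of Hodge classes
is the whole even parameter space, and (B) yields an atom $\alpha$ of $V$ with
\[
h_\alpha=0,\qquad \rho_\alpha=\rho(Z)+2\geqslant2\nu+4>12 .
\]
By (A2) it is an atom of $V\times\PP^1$. This bounds $\nu$ and shows that
$X_P\times\A^1$ is nonrational. If we had $X_P\times\A^1\approx Y\times\A^2$, the
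surface $Y$ would be unirational by Lemma \ref{two}, hence rational by
Castelnuovo's theorem, a contradiction.
\end{proof}

\section{Specialization}\label{special}

Put $k_0=\overline\QQ$ and let $\Omega$ be the field of Puiseux series in $t$ over
$k_0$. By \cite{KT19} (see also \cite{NO21}), to every birational class of
irreducible $\Omega$-varieties $X$ there corresponds an element $\Vol(X)$ of the
free abelian group on the birational classes of irreducible $k_0$-varieties, with
the following property. If $X$ is birationally isomorphic to the geometric generic
fiber of a regular projective flat scheme over $k_0[[t^{1/N}]]$ whose special fiber
$\sum_i D_i$ is a reduced divisor with simple normal crossings, then
\begin{equation}\label{vol}
\Vol(X)=\sum_{J\neq\varnothing}(-1)^{|J|-1}\big[D_J\times\A^{|J|-1}\big],
\qquad D_J:=\bigcap_{i\in J}D_i .
\end{equation}
Here the class of a disjoint union is the sum of the classes of its components.
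Such schemes exist by semistable reduction \cite{KKMS73}. Multiplying one of them
by $\PP^r$, we see that $\Vol(X\times\A^r)$ is obtained by multiplying every term
of \eqref{vol} by $\A^r$.

The next lemma is an analogue of Matsusaka's theorem on specializations of ruled
varieties \cite{Mat68}. It allows us to work with a single component of a
degeneration.

\begin{lemma}\label{comp}
Let $\mathcal U$ be a smooth quasiprojective scheme over $k_0[t]$. Assume that
$X:=\mathcal U\otimes_{k_0[t]}\Omega$ and the fiber $D$ over $t=0$ are nonempty
and irreducible, and that $D\times\A^1$ is not $2$-ruled. Then $[D\times\A^1]$ has
a positive coefficient in $\Vol(X\times\A^1)$, and $X\times\A^1$ is not $2$-ruled.
\end{lemma}

\begin{proof}
Apply semistable reduction to a projective closure of $\mathcal U$. The resulting
scheme maps properly and birationally onto a base change of this closure. That
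base change is smooth at the generic point of $D$, so the map is an isomorphism
there. Hence, $D\approx D_i$ for some $i$. In the sum
\[
\Vol(X\times\A^1)=\sum_{J\neq\varnothing}(-1)^{|J|-1}\big[D_J\times\A^{|J|}\big]
\]
the terms with $|J|\geqslant2$ are $2$-ruled, and those with $|J|=1$ have positive
sign. This proves the first claim. The second follows, since all the terms of
$\Vol(Y\times\A^2)$ are $2$-ruled.
\end{proof}

\begin{lemma}\label{cancel}
Let $B$ be an irreducible variety that is not uniruled, and let $V$, $V'$ be
unirational varieties.
\begin{itemize}
\item[(a)] If $B\times V$ is $2$-ruled, then so is $V$.
\item[(b)] If $B\times V\approx B\times V'$, then $V\approx V'$.
\end{itemize}
\end{lemma}

\begin{proof}
If $U$ is unirational, every dominant rational map $Y\times U\dashrightarrow B$
factors through $Y$; otherwise $B$ would be uniruled. Hence, a birational
isomorphism $Y\times\A^2\dashrightarrow B\times V$ is a map over $B$ for some
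dominant $Y\dashrightarrow B$. Passing to the fibers over a general point
$b\in B$, we get $Y_b\times\A^2\approx V$. This proves (a). For the same reason a
birational isomorphism $B\times V\dashrightarrow B\times V'$ and its inverse
descend to $B$. So it maps a general fiber birationally onto a fiber, which
proves (b).
\end{proof}

For $m\geqslant3$ and $e\geqslant1$ consider the $m$-dimensional hypersurface
\begin{equation}\label{X}
X_{m,e}\colon\qquad y^2-108(1-h^{6e})z^2=x^3-3x-2h^{3e}
\end{equation}
in the space with coordinates $x,y,z,w_1,\dots,w_{m-2}$, where $h=w_1$ if $m=3$,
and
\[
h=f/t,\qquad f:=w_1^{m-1}+\dots+w_{m-2}^{m-1}-1,\qquad\text{if }m\geqslant4 .
\]

\begin{theorem}\label{var}
Let $m\geqslant3$. Then
\begin{itemize}
\item[(i)] $X_{m,e}\times\A^2$ is rational;
\item[(ii)] $X_{m,e}\times\A^1$ is not $2$-ruled; in particular, it is
nonrational and $X_{m,e}$ is not $1$-ruled;
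\item[(iii)] every birational class contains $X_{m,e}\times\A^1$ for only finitely
many $e$.
\end{itemize}
\end{theorem}

\begin{proof}
The threefold $X_{3,e}$ is $X_P$ for the polynomial $P$ from Example \ref{ex1},
and $X_{m,e}$ is obtained from it by the base change $u=h$. So (i) follows from
Lemma \ref{two} for $K=k(u)$ by extending scalars to $k(w_1,\dots,w_{m-2})$. For
$m=3$, (ii) and (iii) follow from Lemma \ref{one}(b).

Let $m\geqslant4$. As $X_{m,e}$ is defined over $\QQ(t)$, it suffices to prove
(ii) and (iii) over $\Omega$. The closure in $\PP^{m-2}$ of the hypersurface
$B:=\{f=0\}$ is smooth and irreducible and has trivial canonical class. Hence, $B$
is not uniruled. Let $X_{3,e}^{\rm sm}$ be the smooth locus of $X_{3,e}$ over
$k_0$. The equation $f=tu$ defines a subscheme
\[
\mathcal U\subset(\A^{m-2}\setminus\{0\})\times X_{3,e}^{\rm sm}\times
\operatorname{Spec}k_0[t].
\]
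It is smooth over $k_0[t]$, because $df$ vanishes only at the origin. Its geometric
generic fiber is a dense open subset of $X_{m,e}$, and its fiber over $t=0$ is
$D_e:=B\times X_{3,e}^{\rm sm}$.

By Lemma \ref{cancel} and the case $m=3$, the variety $D_e\times\A^1$ is not
$2$-ruled, and every birational class contains $D_e\times\A^1$ for only finitely
many $e$. Lemma \ref{comp} now gives (ii) and shows that $[D_e\times\A^1]$ occurs
in $\Vol(X_{m,e}\times\A^1)$. The latter is a finite sum that depends only on the
birational class of $X_{m,e}\times\A^1$. This gives (iii).
\end{proof}

\section{Connected subgroups, maximal tori}\label{tori}

\begin{theorem}\label{main}
Let $n\geqslant5$ and let $G$ be a connected affine algebraic group of dimension
$d$. The following properties are equivalent:
\begin{itemize}
\item[(i)] $G$ can be realized as an algebraic subgroup of $\Cr_n$ that acts on
$\A^n$ locally freely and whose invariant field $k(\A^n)^G$ is not pure over $k$;
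\item[(ii)] $1\leqslant d\leqslant n-3$.
\end{itemize}
If they hold, there are infinitely many pairwise nonconjugate subgroups as in
{\rm(i)} whose invariant fields become pure after adjoining $\min(d,2)$ variables,
and not after adjoining fewer.
\end{theorem}

\begin{proof}
Assume (i). Clearly, $d\neq0$. The field $k(\A^n)^G$ is unirational of
transcendence degree $n-d$, so $n-d\geqslant3$ by the theorems of L\"uroth and
Castelnuovo.

Assume (ii) and put
\begin{equation}\label{Y}
Y_e:=\begin{cases}X_{n-d,e}&\text{if }d\geqslant2,\\
X_{n-2,e}\times\A^1&\text{if }d=1.\end{cases}
\end{equation}
The underlying variety of $G$ is rational. Hence, $G\times Y_e\approx\A^n$ by
Theorem \ref{var}(i). Left translations on the first factor realize $G$ as a
subgroup of $\Cr_n$ that acts locally freely, with invariant field $k(Y_e)$. By
Theorem \ref{var}(i),(ii), the least $r$ for which $Y_e\times\A^r$ is rational is
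$\min(d,2)$. Conjugate subgroups have $k$-isomorphic invariant fields, so Theorem
\ref{var}(iii) gives infinitely many conjugacy classes.
\end{proof}

Let $T$ be a torus in $\Cr_n$. Its action is locally free, and there is a
$T$-equivariant birational isomorphism
\begin{equation}\label{split}
\A^n\approx T\times Y,\qquad\text{where }k(Y)=k(\A^n)^T;
\end{equation}
see \cite[Lemma 4 and the proof of Theorem 1]{Pop13}. The torus $T$ is linearizable
if and only if $Y$ is rational \cite[Theorem 4]{Pop13}.

\begin{lemma}\label{over}
In \eqref{split}, the variety $Y$ is $r$-ruled if and only if $T$ lies in a torus
of $\Cr_n$ of dimension $\dim T+r$.
\end{lemma}

\begin{proof}
If $Y\approx\mathbf G_m^r\times Y'$, then $T\times\mathbf G_m^r$ acts faithfully on
$T\times Y$. Conversely, let $T\subseteq T'$. Applying \eqref{split} to $T'$, we
get $\A^n\approx T'\times Y'$; whence $Y\approx(T'/T)\times Y'$.
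\end{proof}

\begin{theorem}\label{max}
\
\begin{itemize}
\item[(a)] Let $d\geqslant2$. The group $\Cr_n$ has a $d$-dimensional maximal torus
if and only if $d=n$ or $d\leqslant n-3$. For $d\leqslant n-3$ such tori form
infinitely many conjugacy classes.
\item[(b)] Let $n\geqslant5$. The group $\Cr_n$ has infinitely many conjugacy
classes of one-dimensional tori that lie in no three-dimensional torus.
\item[(c)] Let $n\geqslant5$. The group $\Cr_n$ has a nonlinearizable
$d$-dimensional torus if and only if $1\leqslant d\leqslant n-3$.
\end{itemize}
\end{theorem}

\begin{proof}
By \cite[Corollaries 2 and 4]{Pop13}, the $n$-dimensional tori of $\Cr_n$ are
maximal, and there are no maximal tori of dimension $n-2$, $n-1$ or $>n$. Let
$1\leqslant d\leqslant n-3$ and $n\geqslant5$ (for $d\geqslant2$ the last
inequality is automatic). Take $G=\mathbf G_m^d$ in the proof of Theorem
\ref{main}. By Theorem \ref{var}(ii), the variety \eqref{Y} is not $1$-ruled if
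$d\geqslant2$, and it is not $2$-ruled if $d=1$. So Lemma \ref{over} yields (a) and
(b). Part (c) follows from Theorem \ref{main} and the above criterion of
linearizability.
\end{proof}

By \cite[Theorem 6]{Pop13}, a $d$-dimensional torus of $\Cr_n$ becomes linearizable
in $\Cr_{n+d}$. The last assertion of Theorem \ref{main} gives

\begin{corollary}
For $d=1,2$ and every $n\geqslant5$, the number $n+d$ in this statement cannot be
decreased.
\end{corollary}

\begin{remark}
Theorem \ref{max} decides the existence of a $d$-dimensional maximal torus in
$\Cr_n$ for all $d\geqslant2$. By Lemma \ref{over}, the remaining case $d=1$,
$n\geqslant4$ asks for an $(n-1)$-dimensional variety $Y$ that is not $1$-ruled and
such that $Y\times\A^1$ is rational. We have neither constructed such a variety nor
excluded its existence. For $n=4$ this is also the question whether Theorem
\ref{main} holds in $\Cr_4$.
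\end{remark}

\section{Elements of infinite order}\label{elements}

\begin{theorem}\label{order}
Let $n\geqslant2$. The group $\Cr_n$ contains a nonlinearizable, but stably
linearizable element of infinite order if and only if $n\geqslant4$.
\end{theorem}

\begin{proof}
For $n\geqslant5$ such an element exists by \cite[Corollary 6]{Pop13}.

Let $n=4$. Take $P$ from Example \ref{ex2}. By Lemma \ref{one}(a), $X_P$ is
nonrational. Let $\widetilde X$ be obtained from $X_P$ by the base change
$u=(1-v^2)/(1+v^2)$, and let $\sigma$ be its involution $v\mapsto-v$. Then
$k(\widetilde X)^\sigma=k(X_P)$. The discriminant $a$ is a square in $k(v)$, so
$\widetilde X$ is rational. By Lemma \ref{two} there is a birational isomorphism
$X_P\times\A^2\approx\A^1\times\A^4$ over the $u$-line. Its base change transforms
$\sigma\times{\rm id}$ into the linear involution $v\mapsto-v$ of $\A^1\times\A^4$.

Let $g\in\Cr_4$ act on $\widetilde X\times\A^1$ by
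$(\xi,s)\mapsto(\sigma(\xi),2s)$. It has infinite order, and we have just seen that
it is linearizable in $\Cr_6$. The invariant field of $g^2$ is $k(\widetilde X)$.
Hence, that of $g$ is $k(X_P)$, which is not pure over $k$. But the invariant field
of a linear element is pure, since such an element is triangular in some basis; see
\cite[Theorem 10]{Pop13}. So $g$ is nonlinearizable.

Now let $n\leqslant3$ and let $g\in\Cr_n$ be a stably linearizable element of
infinite order. The degrees of its powers are bounded, so the closure $G$ of the
group generated by $g$ is an affine algebraic subgroup of $\Cr_n$, see \cite{BF13}.
In some $\Cr_N$ it is conjugate to a linear group. Since $G$ has a dense cyclic
subgroup, $G=H\times M$, where $M$ is finite cyclic and $H\neq\{1\}$ is either a
torus or the product of a torus and $\mathbf G_a$. A faithful rational action of
such a group is locally free, as the stabilizer of a point is the product of its
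stabilizers in the diagonalizable and unipotent parts. Every $H$-torsor over a
field is trivial. Hence, there is a $G$-equivariant birational isomorphism
\[
\A^n\approx H\times Y,
\]
where $H$ acts on the first factor by translations and $M$ acts on the second. The
variety $Y$ is unirational of dimension $\leqslant2$, hence rational. The action of
$M$ on $Y$ is stably linearizable because $H$ is a rational variety.

We claim that this action is linearizable. This is clear for $\dim Y\leqslant1$. If
$\dim Y=2$, then, by Bogomolov and Prokhorov \cite{BP13}, a stably linearizable
element of prime order fixes pointwise no curve of positive genus. By Blanc
\cite{Bla09}, a finite cyclic subgroup of $\Cr_2$ none of whose nontrivial elements
fixes such a curve is linearizable. This proves the claim.

Thus, $g$ is conjugate either to a diagonal element or to an element
\[
(x_1,\dots,x_n)\mapsto(x_1+1,\lambda_2x_2,\dots,\lambda_nx_n).
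\]
As $n\geqslant2$, the latter is linear in the coordinates $x_1x_2,x_2,\dots,x_n$.
\end{proof}

\end{document}
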